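# Regularized multiple tests are nearly optimal against every alternative in statistical inverse problems

Claude

*Autonomous unpublished manuscript*

**Abstract.** Minimax detection boundaries in statistical inverse problems are known for many particular operators and smoothness classes. We give one deterministic formula, of entropy type, that holds for every operator and every bounded alternative. It is exact up to a power of the logarithm of the signal-to-noise ratio, and it requires no convexity, symmetry or bound on the dimension. Equivalently, whatever any test detects in Gaussian white noise is also detected, at a polylogarithmically smaller noise level, by a Bonferroni combination of chi-square tests on a fixed list of subspaces. Some logarithmic loss is unavoidable. For nonnegative data, as in the deconvolution of densities, linear tests suffice and the loss is at most the square root of a logarithm.

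## 1 Introduction

### 1.1 Setup

Let $T:\mathcal X\to\mathcal Y$ be a bounded linear operator from a real Banach space into a real Hilbert space. We observe
$$Y=Tu^\dagger+\sigma Z, \tag{1.1}$$
where $\sigma>0$ is known and $Z$ is Gaussian white noise on $\mathcal Y$. Given a set $\mathcal A\subset\mathcal X$, we test
$$H_0:u^\dagger=0\qquad\text{vs.}\qquad H_1:u^\dagger\in\mathcal A. \tag{1.2}$$
Every simple null hypothesis reduces to this one by subtraction. Typically, $\mathcal A$ consists of the elements of a smoothness class that have a large norm, or that exhibit one of a family of local features. The problem depends only on $\Theta:=T\mathcal A$. We write $\mathbb P_g$ for the law of $Y$ when $Tu^\dagger=g$.

### 1.2 Detection and regularization

Kretschmann, Wachsmuth and Werner [13] test a linear feature of $u^\dagger$ by thresholding $\langle Y,\Phi\rangle$ for a probe element $\Phi\in\mathcal Y$, and they determine the most powerful probe. A Bayesian variant is studied in [14]. The best probe depends on $u^\dagger$, its data-driven substitute in [13] needs a second sample, and its optimality refers to a family of linear tests.

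For (1.2), one can instead fix many probes, or spaces of probes, in advance and correct for multiplicity. This is the model selection test of Baraud, Huet and Laurent [6]. The regularized tests of [18] and the scans of [19] are of a similar kind.

The quality of such tests has been assessed one class at a time. Detection boundaries are known for ellipsoids, $\ell_p$-bodies, Besov bodies and sparse vectors [5, 10, 11]. Kolmogorov widths determine them for quadratically convex orthosymmetric sets [16]; see [17] for algorithms on type-2 sets. Bounds for general combinatorial classes and general sets of directions are given in [2] and [1]. Jia and Polyanskiy [12] compare testing with estimation on orthosymmetric convex sets. They point out that estimation rates are characterized by metric entropy, and they name an analogous characterization for testing as a long-term goal. This leaves two questions.

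- **(Q1)** Can some other procedure detect much weaker signals than every fixed list of probes?
- **(Q2)** Which geometric quantity determines the detection boundary of a general set $\Theta$?

We answer both up to logarithmic factors. The answer to (Q1) is no. The quantity in (Q2) is given by
$$\Gamma(\Theta)^2=\sup_{E_1,E_2,\dots}\ \inf_{g\in\Theta}\ \sup_j\ \frac{|P_{E_j}g|^2}{\sqrt{\dim E_j\,\log(ej)}+\log(ej)}, \tag{1.3}$$
where the $E_j$ are finite-dimensional subspaces of $\mathcal Y$ and $P_{E_j}$ are the orthogonal projections onto them. It measures how many subspaces, and of which dimensions, are needed so that every $g\in\Theta$ has a large projection onto one of them. Up to a power of $\log(3+\sup_\Theta|g|/\sigma)$, problem (1.2) is solvable exactly when $\sigma\le\Gamma(\Theta)$.

### 1.3 Outline

Section 2 defines the tests. Section 3 states the main theorem and reduces it to a bound on the overlap $\langle X,X'\rangle$ of two independent copies of a random vector. Section 4 proves such a bound for priors that satisfy a strong data processing inequality. Section 5 removes this restriction by a self-improving estimate. Section 6 treats nonnegative data, and Section 7 concludes. The standard results (T1)–(T4) that we use are stated in Appendix A.

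Throughout, $|\cdot|$ is the Euclidean or Hilbert–Schmidt norm of a vector, matrix or tensor, and $\|\xi\|_p$ is the $L^p$ norm of a random variable. A primed random element is an independent copy. The vector $G$ is standard Gaussian with law $\gamma$, and $D(\cdot\|\cdot)$ is relative entropy. The letters $C,c$ denote positive absolute constants. We always have $R\ge3$, and $L$ stands for $\log^C R$ with an absolute exponent that may change from line to line. In particular, $L$ absorbs constants.

## 2 Regularized multiple testing

Put $\operatorname{pen}(d,x):=\sqrt{dx}+x$. A *probe list* is a finite or infinite sequence $\mathcal E=(E_j)$ of subspaces of $\mathcal Y$, with dimensions $1\le d_j<\infty$ and orthogonal projections $P_j$. For $\alpha\in(0,1)$, let $x_j:=\log(j(j+1)/\alpha)$. The test $\Psi_{\mathcal E}$ rejects $H_0$ if
$$|P_jY|^2>\sigma^2\big(d_j+2\operatorname{pen}(d_j,x_j)\big)\quad\text{for some }j.$$
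Its power is controlled by
$$\|g\|_{\mathcal E}^2:=\sup_j\frac{|P_jg|^2}{\operatorname{pen}(d_j,\log ej)}.$$
In this notation, $\Gamma(\Theta)=\sup_{\mathcal E}\inf_{g\in\Theta}\|g\|_{\mathcal E}$. We write $\Gamma_1(\Theta)$ for the same supremum over lists of one-dimensional spaces.

**Example 2.1.** If $E_j$ is spanned by the first $2^j$ left singular vectors of a compact $T$, then $\Psi_{\mathcal E}$ is an adaptive spectral cut-off test. If $E_j=\operatorname{span}\{\Phi_j\}$, it combines two-sided linear tests with probe elements $\Phi_j$.

The following guarantee is essentially known [5, 6].

**Theorem 2.2.** *The test $\Psi_{\mathcal E}$ has level $\alpha$. For $\beta\in(0,1)$ there is $C_{\alpha,\beta}\ge1$ such that its power is at least $1-\beta$ whenever $\|Tu^\dagger\|_{\mathcal E}\ge C_{\alpha,\beta}\,\sigma$.*

*Proof.* By [15, Lemma 1], a $\chi^2_d$ variable exceeds $d+2\operatorname{pen}(d,x)$ with probability at most $e^{-x}$. Since $\sum_je^{-x_j}\le\alpha$, the level is $\alpha$.

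Choose $j$ with $\lambda:=|P_jTu^\dagger|^2/\sigma^2\ge\frac12C_{\alpha,\beta}^2\operatorname{pen}(d_j,\log ej)$. If $C_{\alpha,\beta}$ is large, then $2\operatorname{pen}(d_j,x_j)\le\lambda/2$. The variable $|P_jY|^2/\sigma^2$ has mean $d_j+\lambda$ and variance $2d_j+4\lambda$. By Chebyshev's inequality, the test accepts with probability at most $(8d_j+16\lambda)/\lambda^2$, which is at most $\beta$ for large $C_{\alpha,\beta}$. ∎

## 3 Optimal regularized multiple testing

The converse needs only that the alternative is bounded and that some test has nontrivial power on it.

**Assumption 1.** There are $R\ge3$ and $\delta\in[1/R,1]$ such that:

1. $|g|\le R\sigma$ for all $g\in\Theta$.
2. Some possibly randomized test $\Psi$ satisfies $\mathbb P_g[\Psi=1]\ge\mathbb P_0[\Psi=1]+\delta$ for all $g\in\Theta$.

**Theorem 3.1.** *There is an absolute constant $C$ such that Assumption 1 implies*
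$$\Gamma(\Theta)\ge\frac{\delta\,\sigma}{\log^CR}.$$

We first show that a small value of $\Gamma(\Theta)$ yields a prior with small projections onto every fixed subspace. This step is modelled on the duality between spread measures and fractional covers [9, 21].

**Lemma 3.2.** *There is an absolute $c_0>0$ with the following property. If $|g|\le R$ on $\Theta$ and $\Gamma(\Theta)<c_0$, then some random vector $X$ with finitely many values in $\Theta$ satisfies*
$$\big\||PX|^2\big\|_p\le C\operatorname{pen}(\operatorname{rk}P,\ p+\log R) \tag{3.1}$$
*for all $p\ge1$ and all orthogonal projections $P$ of finite rank. The same holds with $\Gamma_1$ and projections of rank one.*

*Proof.* The two cases have the same proof. For integers $k\ge\log R$, let
$$\Theta(P,k):=\{g\in\Theta:|Pg|^2>\operatorname{pen}(\operatorname{rk}P,k)\}.$$
It suffices to find $X$ with $\mathbb P[X\in\Theta(P,k)]\le e^{-k}$ for all $P$ and $k$. Indeed, the least $k$ with $X\notin\Theta(P,k)$ then has $L^p$ norm at most $C(p+\log R)$, which gives (3.1). We suppose that no such $X$ exists and construct a probe list.

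Fix a finite set $\Theta_0\subset\Theta$. The set $\Theta(P,k)$ is empty unless $k\le R^2$ and $\operatorname{rk}P\le R^4$. So there are only finitely many functions $e^k\mathbf 1_{\Theta(P,k)}$ on $\Theta_0$. By the minimax theorem, some convex combination of them is at least $1$ on $\Theta_0$. Hence there is a random projection $\mathbf P$, of rank between $1$ and $R^4$, such that each $g\in\Theta_0$ has an index $k(g)\le R^2$ with
$$\mathbb P[g\in\Theta(\mathbf P,k(g))]\ge e^{-k(g)}R^{-2}.$$

Fix $k$. Let $\chi(x):=\min\{1,(2x-1)_+\}$ and $f_g(P):=\chi(|Pg|^2/\operatorname{pen}(\operatorname{rk}P,k))$. The argument of $\chi$ is the inner product of $g\otimes g$ with an operator of Hilbert–Schmidt norm at most $1$. For independent copies $\mathbf P_1,\dots,\mathbf P_N$, symmetrization and the contraction principle give
$$\mathbb E\max_{g\in\Theta_0}\Big(\mathbb Ef_g(\mathbf P)-\frac1N\sum_{i=1}^Nf_g(\mathbf P_i)\Big)\le\frac{4R^2}{\sqrt N}.$$
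For $N=\lceil17R^8e^{2k}\rceil$, the right side is less than $e^{-k}R^{-2}$. For some realization, every $g$ with $k(g)=k$ therefore satisfies $|\mathbf P_ig|^2>\frac12\operatorname{pen}(\operatorname{rk}\mathbf P_i,k)$ for some $i$.

Concatenate these realizations in increasing order of $k$. Those for $k$ occupy positions $j\le CR^8e^{2k}$, so $\log ej\le Ck$. The resulting list satisfies $\|g\|_{\mathcal E}\ge c_0$ on $\Theta_0$, and its length depends only on $R$.

Finally, direct the finite subsets of $\Theta$ by inclusion. Along a subnet, the dimensions $d_j$ are constant and orthonormal bases of the $E_j$ converge weakly to vectors $\Phi_{j,i}$. Then $|P_jg|^2\to\sum_i\langle\Phi_{j,i},g\rangle^2$ for every $g\in\mathcal Y$. This limit is at most $|g|^2$ and depends only on the projection of $g$ onto the span of the $\Phi_{j,i}$. It is therefore at most the squared projection of $g$ onto any $d_j$-dimensional space containing that span. These spaces show that $\Gamma(\Theta)\ge c_0$. ∎

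Call a random vector $X$ in a Euclidean space *spread* if it takes finitely many values and
$$\big\||PX|^2\big\|_p\le\tfrac1{100}\operatorname{pen}(\operatorname{rk}P,p)$$
for all $p\ge1$ and all orthogonal projections $P$. This condition involves quadratic forms only. The core of the paper is that it controls moment tensors of every order.

**Theorem 3.3.** *If $X$ is spread and $|X|\le R$, then $\|\langle X,X'\rangle\|_k\le Lk$ for all $k\in\mathbb N$.*

We prove this in Sections 4 and 5.

*Proof of Theorem 3.1.* Let $\varepsilon:=\delta\log^{-a}R$ with a large absolute constant $a$, and suppose that $\Gamma(\Theta)<c_0\varepsilon\sigma$. Apply Lemma 3.2 to $\Theta/(\varepsilon\sigma)$, with radius $R_1:=R/\varepsilon\le R^{2+a}$. For the resulting $X$, the vector $X/\sqrt{C\log R_1}$ is spread. Theorem 3.3 gives $\|\langle X,X'\rangle\|_k\le k\log^CR_1$.

The chi-square divergence of the mixture $\mathbb E\,\mathbb P_{\varepsilon\sigma X}$ from $\mathbb P_0$ is therefore
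$$\mathbb Ee^{\varepsilon^2\langle X,X'\rangle}-1\le\sum_{k\ge1}\big(e\,\varepsilon^2\log^CR_1\big)^k\le\delta^2, \tag{3.2}$$
provided that $a$ is large. Here we used $\log R\ge\log3>1$. The total variation distance is then at most $\delta/2$, which contradicts Assumption 1. ∎

**Remark 3.4.** Let $\Psi$ be any test of level $\alpha$. Take for $\Theta$ the set of all $g$ with $|g|\le R\sigma$ at which its power is at least $\alpha+\delta$. By Theorems 2.2 and 3.1, one test $\Psi_{\mathcal E}$ has level $\alpha$ and power at least $1-\beta$ on all of $\Theta$ at noise level $\delta\sigma/(C_{\alpha,\beta}L)$. This answers (Q1). It applies in particular to adaptive tests, Bayesian tests and tests that learn their probes from a second sample.

We now translate the result into separation radii. Let $\mathcal B\subset\mathcal X$ be star-shaped about $0$, with $|Tu|\le1$ on $\mathcal B$. Let $\Delta:\mathcal X\to[0,\infty)$ be positively homogeneous. Examples are $\Delta(u)=\|u\|_{\mathcal X}$ and $\Delta(u)=\sup_{\varphi}\langle\varphi,u\rangle_+$ for a bounded family of features $\varphi\in\mathcal X^*$.

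The minimax radius $\rho^*(\sigma)$ is the infimum of all $\rho$ for which some test of level $\alpha$ has power at least $1-\beta$ on $\{u\in\mathcal B:\Delta(u)\ge\rho\}$. Define the deterministic modulus
$$\bar\rho(\sigma):=\inf_{\mathcal E}\ \sup\{\Delta(u):u\in\mathcal B,\ \|Tu\|_{\mathcal E}\le\sigma\}.$$

**Corollary 3.5.** *If $\delta:=1-\alpha-\beta>0$ and $\sigma\le\min\{\delta,1/3\}$, then*
$$\frac{\delta\,\bar\rho(\sigma)}{\log^C(1/\sigma)}\le\rho^*(\sigma)\le C_{\alpha,\beta}\,\bar\rho(\sigma).$$

*Proof.* Rescaling $u$ shows that $\bar\rho(\lambda\sigma)\le\lambda\bar\rho(\sigma)$ for $\lambda\ge1$. Theorem 2.2 gives $\rho^*(\sigma)\le\bar\rho(C_{\alpha,\beta}\sigma)$, and hence the upper bound.

If $\rho>\rho^*(\sigma)$, then Theorem 3.1 with $R=1/\sigma$ gives a list with $\|Tu\|_{\mathcal E}>\delta\sigma/L$ for all $u\in\mathcal B$ with $\Delta(u)\ge\rho$. Hence $\bar\rho(\delta\sigma/L)\le\rho$, which gives the lower bound. ∎

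**Example 3.6.** The logarithmic factor in Theorem 3.1 cannot be replaced by a constant. Let $\Theta$ consist of all vectors $(\pm i^{-1/4})_{i\le n}$, and let $X$ be uniform on $\Theta$. If $P$ has rank $d$, then $\mathbb E|PX|^2\le2\sqrt d$. The Hanson–Wright inequality [23, Theorem 6.2.1] gives
$$\mathbb P\big[|PX|^2>C\operatorname{pen}(d,x)\big]\le e^{-2x}\qquad(x\ge1).$$
Since $\sum_j(ej)^{-2}<1$, it follows that $\Gamma(\Theta)\le C$.

On the other hand, the statistic $\sum_ii^{-1/2}(Y_i^2-\sigma^2)$ has mean $0$ under $H_0$ and mean at least $\log n$ on $\Theta$. Its variance is at most $C(\sigma^4\log n+\sigma^2)$. So for large $n$, Assumption 1 holds with $\sigma=c\log^{1/4}n$, $R=n$ and $\delta=1/2$.

## 4 Stable priors

We use the following *dyadic resolution* several times. Given a matrix $0\preceq\Lambda\preceq w_0^2I$ and $J\in\mathbb N$, put $w_r:=2^{-r}w_0$. Let $\Pi_r$ be the spectral projection of $\Lambda$ for $(w_{r+1}^2,w_r^2]$ if $0\le r<J$, and for $[0,w_J^2]$ if $r=J$. Then $\sum_r\Pi_r=I$ and $\Pi_r\Lambda\Pi_r\preceq w_r^2\Pi_r$. Moreover,
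$$w_r^2\Pi_r\preceq4\Lambda\quad\text{and}\quad w_r|\Pi_r|\le2\sqrt{\operatorname{tr}\Lambda}\qquad(r<J). \tag{4.1}$$

### 4.1 Third derivatives of convex functions

The next lemma resembles Talagrand's level-two inequality for increasing sets [20]. The analogy between monotonicity and convexity is developed in [7].

**Lemma 4.1.** *Let $h:\mathbb R^n\to\mathbb R$ be smooth and convex, with bounded derivatives of every positive order and $\operatorname{tr}\nabla^2h\le R^2$. Then*
$$|\mathbb E\nabla^3h(G)|\le L\big(|\mathbb E\nabla^2h(G)|+1\big).$$

*Proof.* Write $H:=\nabla^2h(G)$, $\bar H:=\mathbb EH$ and $U:=\mathbb E\nabla^3h(G)$. Integration by parts gives $U_{ika}=\mathbb E[H_{ka}G_i]$, so $|U|\le R^2$ by Bessel's inequality. We may assume that $|U|\ge1$.

Let $U_i:=(U_{ika})_{k,a}$. Resolve $\Lambda:=\sum_iU_i^2$, whose trace is $|U|^2$, with $w_0=R^2$ and $J=\lceil8\log_2R\rceil$. Since $U$ is symmetric,
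$$|U|^2\le6|(I\otimes\Pi_J\otimes\Pi_J)U|^2+6\sum_{r\le l<J}|(\Pi_r\otimes\Pi_l\otimes\Pi_{\ge l})U|^2, \tag{4.2}$$
where $\Pi_{\ge l}:=\Pi_l+\dots+\Pi_J$.

The first squared norm equals $\mathbb E\langle H,K\rangle$ for $K:=\sum_iG_i\Pi_JU_i\Pi_J$. We have $\mathbb EK^2\preceq\Pi_J\Lambda\Pi_J$, so Wick's formula gives
$$\mathbb E\operatorname{tr}K^4\le3\operatorname{tr}(\mathbb EK^2)^2\le3w_J^2|U|^2\le3R^{-8}.$$
Thus $\mathbb E\langle H,K\rangle\le R^2\,\mathbb E\|K\|_{\rm op}\le2$.

Now fix $r\le l<J$ and put $A:=(\Pi_r\otimes\Pi_l\otimes\Pi_{\ge l})U$. Viewed as a matrix with its first, second or third index as the row index, $A$ has operator norm at most $w_r$, $w_l$ and $w_l$, respectively.

Work in an eigenbasis $(e_k)$ of $\Lambda$, and let $v_k:=\sum_{i,a}A_{ika}G_ie_a$. Then $|A|^2=\sum_k\mathbb E\langle e_k,Hv_k\rangle$, where only $e_k\in\operatorname{ran}\Pi_l$ contribute. Since $H\succeq0$, the Cauchy–Schwarz inequality and integration by parts give
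$$|A|^4\le\langle\bar H,\Pi_l\rangle\sum_k\mathbb E\langle v_k,Hv_k\rangle=\langle\bar H,\Pi_l\rangle\,(\mathrm I+\mathrm{II}), \tag{4.3}$$
where
$$\mathrm I:=\sum A_{ika}A_{ikb}\bar H_{ab},\qquad \mathrm{II}:=\sum A_{ika}A_{jkb}\,\mathbb E\,\partial_{ijab}h(G).$$
The matrix paired with $\bar H$ in $\mathrm I$ is positive semidefinite, with operator norm at most $w_l^2$ and trace at most $|U|^2$. Hence $\mathrm I\le w_l|U||\bar H|$.

In $\mathrm{II}$ we exchange the roles of the pairs $(i,j)$ and $(a,b)$. Realize $G=(G'+G'')/\sqrt2$ with independent standard Gaussian vectors $G',G''$. Then
$$\mathrm{II}=2\,\mathbb E\langle H,M\rangle,\qquad M_{ij}:=\sum_{a,b}\Big(\sum_kA_{ika}A_{jkb}\Big)G'_aG''_b.$$
Arrange the tensor in parentheses as a matrix with $i$ among the row indices and $j$ among the column indices. There are four ways to do so. Each is a composition of two of the matrices obtained from $A$, tensored with identities:

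| Rows; columns | Composition | Norm at most |
|---|---|---|
| $i$; $jab$ | $i\to(k,a)$, then $k\to(j,b)$ | $w_rw_l$ |
| $iab$; $j$ | $(i,a)\to k$, then $(k,b)\to j$ | $w_lw_r$ |
| $ia$; $jb$ | $(i,a)\to k$, then $k\to(j,b)$ | $w_l^2$ |
| $ib$; $ja$ | $b\to(j,k)$, then $(i,k)\to a$ | $w_l^2$ |

All four norms are at most $w_rw_l$. By (4.1), the indices $i,j,k$ take at most $4^J$ values each. The vectors $(A_{ika})_a$ therefore span at most $16^J$ dimensions, and we may restrict $G',G''$ to this span. Apply (T1) to $G'$ and then to $G''$, with $p=\lceil4\log_2R\rceil$. This yields $\big\|\|M\|_{\rm op}\big\|_p\le\lambda:=Lw_rw_l$.

Since $H\succeq0$, we have $\langle H,M\rangle\le\langle H,\Pi_r\rangle\|M\|_{\rm op}$. Splitting according to whether $\|M\|_{\rm op}\le2\lambda$, and using (4.1), we obtain
$$\mathrm{II}\le4\lambda\big(\langle\bar H,\Pi_r\rangle+R^22^{-p}\big)\le Lw_l\big(|U||\bar H|+1\big).$$
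By (4.1) again, $w_l\langle\bar H,\Pi_l\rangle\le2|U||\bar H|$. So (4.3) gives $|A|^2\le L|U|(|\bar H|+1)$. Insert this into (4.2) and divide by $|U|$. ∎

### 4.2 Stability

Call a finitely supported probability measure $\nu$ on $\mathbb R^n$ *$\eta$-stable* if
$$D(\mu*\gamma\,\|\,\nu*\gamma)\le\eta\,D(\mu\|\nu)\quad\text{for all probability measures }\mu.$$
This is a strong data processing inequality in the sense of [3]. It is invariant under translations. It is also preserved by linear contractions $A$. Indeed, a change of law of $AX$ lifts to one of $X$ with the same relative entropy, and an observation of $AX$ in standard Gaussian noise can be simulated from $X+G$.

We write $m_\nu$ and $\Sigma_\nu$ for the mean and covariance of $\nu$, and put
$$F_\eta(\mu):=D(\mu*\gamma\|\gamma)-\eta\sum_x\mu(x)\log\mu(x).$$
This function is continuous on the probability measures on any finite set. Parts 1 and 2 of the next lemma are versions of known facts [3, 4].

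**Lemma 4.2.**

1. *Let $\ell$ be affine. Every maximizer of $F_\eta-\ell$ among the probability measures on a finite set is $\eta$-stable.*
2. *If $\nu$ is $\frac14$-stable and $X\sim\nu$, then $\operatorname{Var}\mathbb E[f(X+G)|X]\le\frac14\operatorname{Var}f(X+G)$ for every bounded or linear $f$. In particular, $\Sigma_\nu\preceq I$.*
3. *If in addition $m_\nu=0$, then for all $\mu$ and all $0\preceq Q\preceq I$,*
$$\mathbb E_\mu\langle X,QX\rangle\le D(\mu\|\nu)+8\big(\langle\Sigma_\nu,Q\rangle+|Q|^2\big).$$

*Proof.* 1. Let $\nu$ be a maximizer. For $\mu\ll\nu$,
$$0\ge(F_\eta-\ell)(\mu)-(F_\eta-\ell)(\nu)=D(\mu*\gamma\|\nu*\gamma)-\eta D(\mu\|\nu)+\ell_1(\mu),$$
where $\ell_1$ is affine and $\ell_1(\nu)=0$. Both divergences are $O(|\mu-\nu|^2)$, and $\nu$ lies in the relative interior of $\{\mu\ll\nu\}$. Hence $\ell_1=0$.

2. Stability and (T4) give
$$\log\mathbb Ee^{4\,\mathbb E[f(X+G)|X]}\le4\log\mathbb Ee^{f(X+G)}. \tag{4.4}$$
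Replace $f$ by $\varepsilon f$ and compare the terms of order $\varepsilon^2$. Linear functions $f$ give $\Sigma_\nu\preceq\frac14(\Sigma_\nu+I)$.

3. The function $\psi(\theta):=\theta^{-1}\log\mathbb E_\nu e^{\theta\langle X,QX\rangle}$ is nonnegative and nondecreasing, and $\psi(0+)=\langle\Sigma_\nu,Q\rangle$. Let $f(y):=\lambda\langle y,Qy\rangle$ with $0<\lambda\le\frac14$. Gaussian integration gives
$$\log\mathbb E[e^{f(X+G)}|X]\le\lambda\operatorname{tr}Q+2\lambda^2|Q|^2+\frac{\lambda}{1-2\lambda}\langle X,QX\rangle.$$
With $\theta=4\lambda$, inequality (4.4) therefore yields
$$\psi(\theta)\le\tfrac12\theta|Q|^2+(1+\theta)\,\psi(\theta/2)\qquad(0<\theta\le1).$$
Iterating from $\theta=1$ gives $\psi(1)\le e^2(\langle\Sigma_\nu,Q\rangle+|Q|^2)$. Now apply (T4). ∎

### 4.3 The overlap of a stable prior

We next show that the first two moments of a stable prior control its detectability. Bounding the growth of a covariance through a third-order tensor is a scheme from stochastic localization [8].

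**Lemma 4.3.** *There is an absolute constant $C_1$ such that the following holds. If $\mu$ is $\frac14$-stable, $X\sim\mu$, $|X|\le R$ and $0<s\le\log^{-C_1}R$, then*
$$D\big(\operatorname{Law}(\sqrt sX+G)\,\|\,\gamma\big)\le C\big(s|m_\mu|^2+s^2|\Sigma_\mu|^2+1\big).$$

*Proof.* Put $t:=\log^{-C_1/2}R$ and $W:=\sqrt{s/t}\,X$. Let
$$h(y):=\log\mathbb Ee^{\langle W,y\rangle-|W|^2/2}.$$
Then $\nabla h(y)$ and $\nabla^2h(y)$ are the conditional mean and covariance of $W$ given $W+G=y$. In particular, $h$ satisfies the assumptions of Lemma 4.1.

Let $(B_\tau)$ be a Brownian motion independent of $X$. For $0\le\tau\le1$, define
$$M^{(i)}_\tau:=\mathbb E[\nabla^ih(W+B_1)\,|\,X,B_\tau],\qquad a_i(\tau):=\mathbb E|M^{(i)}_\tau|^2.$$
By Itô's formula, $\frac{d}{d\tau}a_i=a_{i+1}$. Lemma 4.1, applied to the functions $y\mapsto h(x+\sqrt{1-\tau}\,y)$, gives $a_3\le L(a_2+1)$ on $[0,\frac12]$. For large $C_1$, Gronwall's inequality and the monotonicity of $a_2$ give
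$$a_2(t)\le2a_2(0)+1,\qquad a_1(t)\le a_1(0)+t\,a_2(t).$$

The variable $M^{(i)}_t$ is a bounded function of $(\sqrt s/t)X+B_t/\sqrt t$, and $\sqrt s/t\le1$. Lemma 4.2(2), applied to each coordinate, therefore gives
$$a_i(0)\le|\mathbb EM^{(i)}_t|^2+\tfrac14a_i(t).$$
Moreover, $\mathbb EM_t^{(1)}=\sqrt{s/t}\,m_\mu$ and $0\preceq\mathbb EM_t^{(2)}\preceq(s/t)\Sigma_\mu$. Combining these facts, we find
$$a_2(t)\le4(s/t)^2|\Sigma_\mu|^2+2,\qquad t\,a_1(t)\le C\big(s|m_\mu|^2+s^2|\Sigma_\mu|^2+1\big).$$

Finally, let $\xi_\tau:=\tau W+B_\tau$. Then $\xi_t/\sqrt t$ has the law of $\sqrt sX+G$. The gradient of its log-density relative to $\gamma$, evaluated at $\xi_t/\sqrt t$, is $\sqrt t\,\mathbb E[W|\xi_t]$. Since $\xi_t-t\xi_1$ is independent of $(W,\xi_1)$,
$$\mathbb E[W|\xi_t]=\mathbb E[\nabla h(\xi_1)|\xi_t]=\mathbb E[M^{(1)}_t|\xi_t].$$
By the Gaussian logarithmic Sobolev inequality, the relative entropy is at most $\frac12t\,a_1(t)$. ∎

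**Theorem 4.4.** *Let $\nu$ be centred and $\frac18$-stable, and let $X\sim\nu$ satisfy $|X|\le R$. Then for every even $k\ge2$,*
$$\|\langle X,X'\rangle\|_k\le C\sqrt k\,|\Sigma_\nu|+Lk.$$

*Proof.* Let $f(x):=\mathbb E\langle x,X'\rangle^k\ge0$ and $M:=\mathbb Ef(X)=|\mathbb EX^{\otimes k}|^2$. We may assume that $M>0$. Among the probability measures on $\operatorname{supp}\nu\cap\{f>0\}$, let $\mu$ maximize
$$\mathbb E_\mu\log f-D(\mu\|\nu)+4D(\mu*\gamma\|\nu*\gamma).$$
This functional is $4F_{1/4}$ plus an affine function, so $\mu$ is $\frac14$-stable. Its value at $f\nu/M$ is at least $\log M$. With $\kappa:=D(\mu\|\nu)$, the stability of $\nu$ therefore gives
$$\log M\le\mathbb E_\mu\log f-\kappa/2. \tag{4.5}$$

Apply Lemma 4.2(3), first with the projection onto the span of $m_\mu$ and then with $Q=\Sigma_\mu/16\preceq I$. This yields
$$|m_\mu|^2\le\kappa+16,\qquad|\Sigma_\mu|^2\le C\big(\kappa+|\Sigma_\nu|^2\big).$$
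By Lemma 4.3, there is thus an absolute constant $C_2$ such that for $0<s\le s_0:=\log^{-C_2}R$ and $\tilde X\sim\mu$,
$$D\big(\operatorname{Law}(\sqrt s\tilde X+G)\,\|\,\gamma\big)\le\kappa+C\big(s^2|\Sigma_\nu|^2+1\big). \tag{4.6}$$

Extend $f$ to a homogeneous polynomial on $\mathbb C^n$, and let $\zeta:=G+\mathrm iG'$. Wick's formula gives $\mathbb E|f(\zeta)|^2=2^kk!\,M$. The law of $\zeta$ is invariant under multiplication by complex numbers of modulus one. So subharmonicity gives $\log|f(x)|\le\mathbb E\log|f(x+\zeta)|$. Together with (T4) and (4.6), this implies
$$k\log s+2\,\mathbb E_\mu\log f\le\mathbb E\log|f(\sqrt s\tilde X+\zeta)|^2\le\kappa+C\big(s^2|\Sigma_\nu|^2+1\big)+\log(2^kk!\,M).$$
On inserting (4.5), the term $\kappa$ cancels and we obtain
$$M\le(2k/s)^k\,e^{C(s^2|\Sigma_\nu|^2+1)}.$$
Choose $s=\min\{s_0,\sqrt k/|\Sigma_\nu|\}$. ∎

## 5 Spread priors

A spread prior need not be stable. We will write it as a mixture of stable priors. Theorem 4.4 then bounds its overlap by the *square root* of the overlap of a random matrix built from the conditional covariance. This matrix turns out to be spread again, so the best constant in Theorem 3.3 is bounded in terms of its own square root.

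### 5.1 Positive semidefinite random matrices

For positive semidefinite matrices, control of linear forms implies control of quadratic forms.

**Lemma 5.1.** *Let $S\succeq0$ be a random matrix with finitely many values and $\operatorname{tr}S\le R^2$. Suppose that $\|\langle S,Q\rangle\|_p\le\sqrt p\,|Q|$ for all symmetric $Q$ and all $p\ge1$. Then $S/L$ is spread as a vector in the space of symmetric matrices.*

*Proof.* Let $Q_1,\dots,Q_d$ be orthonormal symmetric matrices, and put $Q(v):=\sum_av_aQ_a$. We have to show that
$$\Big\|\sup_{|v|\le1}\langle S,Q(v)\rangle\Big\|_{2p}\le L\big((dp)^{1/4}+\sqrt p\big). \tag{5.1}$$
Since $|S|\le R^2$, we may assume that $d\le R^8$. Resolve $\Lambda:=\sum_aQ_a^2$ with $w_0=\sqrt d$ and $J=\lceil6\log_2R\rceil$. Then
$$\|w_r\langle S,\Pi_r\rangle\|_{2p}\le C\sqrt{dp}\qquad(0\le r\le J). \tag{5.2}$$
For $r<J$ this follows from (4.1), and for $r=J$ from $w_J\operatorname{tr}S\le1$.

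There are at most $L$ pairs $(r,l)$. So it suffices to prove (5.1) with $M(v):=\Pi_rQ(v)\Pi_l$ in place of $Q(v)$.

Let $\theta:=(dp)^{-1/4}$ and $\phi_r(x):=\min\{\sqrt x,\ x/(\theta w_r)\}$. For $\lambda\ge0$,
$$\big(\theta w_r+\phi_l(\lambda^2)\big)\big(\theta w_l+\phi_r(\lambda^2)\big)\ge\lambda^2.$$
Indeed, either both minima equal $\lambda$, or one of the products $\theta w_l\phi_l(\lambda^2)$ and $\theta w_r\phi_r(\lambda^2)$ equals $\lambda^2$. Since $S\succeq0$, it follows for all vectors $x,y$ that
$$2\lambda\langle x,Sy\rangle\le\big(\theta w_r+\phi_l(\lambda^2)\big)\langle x,Sx\rangle+\big(\theta w_l+\phi_r(\lambda^2)\big)\langle y,Sy\rangle.$$
Summing over a singular value decomposition of $M=M(v)$ gives
$$2\langle S,M\rangle\le\theta w_r\langle S,\Pi_r\rangle+\theta w_l\langle S,\Pi_l\rangle+\langle S,\phi_l(MM^\top)\rangle+\langle S,\phi_r(M^\top M)\rangle. \tag{5.3}$$
By (5.2), the first two terms have $L^{2p}$ norm at most $C(dp)^{1/4}$. We treat the third term; the fourth is symmetric to it.

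Let $M_a:=\Pi_rQ_a\Pi_l$, and let $\mathbf G$ be a matrix with independent standard Gaussian entries. Then $\langle\mathbf G,M(v)M(v)^\top\rangle=\langle v,Kv\rangle$, where $K_{ab}:=\langle\mathbf G,M_aM_b^\top\rangle$. For $|v|\le1$,
$$\mathbb E|Kv|^2=\mathbb E|K^\top v|^2=\sum_b|M(v)M_b^\top|^2\le w_l^2,$$
because $\sum_bM_b^\top M_b\preceq\Pi_l\Lambda\Pi_l$ and $|M(v)|\le1$. By (T1), the set $\{M(v)M(v)^\top:|v|\le1\}$ has Gaussian width at most $Lw_l$.

The function $\phi_l$ is $(\theta w_l)^{-1}$-Lipschitz. By (T3), the image of this set under $\phi_l$ has width at most $L/\theta$. The image contains $0$, and it lies in the unit ball because $|\phi_l(MM^\top)|\le|M|$. By (T2), the supremum over $v$ of the third term in (5.3) has $L^{2p}$ norm at most $L/\theta+C\sqrt p$. This proves (5.1). ∎

### 5.2 Decomposition into stable priors

Put $\Xi(X):=\log\mathbb Ee^{|X|^2}$.

**Lemma 5.2.** *Let $X$ be spread. There is a random variable $V$ with finitely many values, defined jointly with $X$, such that every conditional law of $X$ given $V$ is $\frac18$-stable and*
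$$\Xi(\mathbb E[X|V])\le\tfrac12\,\Xi(X)+\tfrac18.$$

*Proof.* Let $\pi$ be the law of $X$. Consider $F:=F_{1/8}$ on the simplex of probability measures on $\operatorname{supp}\pi$. Its concave envelope has a supporting affine function $\ell\ge F$ at the interior point $\pi$. By compactness and Carathéodory's theorem, there is a finite mixture $\pi=\sum_vp_v\nu_v$ with $p_v>0$ and $\sum_vp_vF(\nu_v)=\ell(\pi)$. Hence $F(\nu_v)=\ell(\nu_v)$ for all $v$, and each $\nu_v$ is $\frac18$-stable by Lemma 4.2(1). Let $V$ be the mixture label.

Let $(q_v)$ be any probability vector, and put $\pi_q:=\sum_vq_v\nu_v$. Then $\sum_vq_vF(\nu_v)=\ell(\pi_q)\ge F(\pi_q)$. Consequently,
$$\tfrac18\sum_vq_vD(\nu_v\|\pi_q)\le\sum_vq_vD(\nu_v*\gamma\|\gamma)\le\tfrac12\,\mathbb E_{\pi_q}|X|^2.$$
We have $D(\pi_q\|\pi)\le D(q\|p)$. Hence (T4) gives $\mathbb E_{\pi_q}|X|^2\le\Xi(X)+D(q\|p)$, and therefore
$$\sum_vq_vD(\nu_v\|\pi)=\sum_vq_vD(\nu_v\|\pi_q)+D(\pi_q\|\pi)\le4\,\Xi(X)+5D(q\|p).$$

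Since $X$ is spread, every unit vector $x$ satisfies $\mathbb Ee^{8\langle x,X\rangle^2}\le\sum_{j\ge0}(16e/100)^j\le2$. By (T4), it follows that $8|m_\nu|^2\le1+D(\nu\|\pi)$ for every $\nu$. Thus
$$\sum_vq_v|m_{\nu_v}|^2-D(q\|p)\le\tfrac18+\tfrac12\,\Xi(X).$$
The supremum of the left side over $q$ is $\Xi(\mathbb E[X|V])$. ∎

### 5.3 Proof of Theorem 3.3

It suffices to treat even $k$. Put
$$N_k(X):=\|\langle X,X'\rangle\|_k^{1/2}=|\mathbb EX^{\otimes k}|^{1/k}.$$
If $X_1$ and $X_2$ are independent, the Cauchy–Schwarz inequality for tensors gives
$$\|\langle X_1,X_2\rangle\|_k\le N_k(X_1)N_k(X_2). \tag{5.4}$$
By (5.4) and Minkowski's inequality, $N_k$ satisfies the triangle inequality for arbitrary, possibly dependent, summands.

Fix $R$. Let $\omega$ be the supremum of $N_k(X)^2/k$ over all even $k$ and all spread $X$ with $|X|\le R$, in all dimensions. Clearly $\omega\le R^2<\infty$. We will show that
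$$\omega\le L(\sqrt\omega+1), \tag{5.5}$$
which implies $\omega\le L$.

**Step 1: passage to a random matrix.** Let $X$ be spread with $|X|\le R$, and take $V$ from Lemma 5.2. Put $W:=X-\mathbb E[X|V]$, so that $|W|\le2R$. The matrix $\Sigma_V:=\operatorname{Cov}(X|V)$ satisfies $\Sigma_V\preceq I$ and $\operatorname{tr}\Sigma_V\le R^2$. Resolve it with $w_0=1$ and $J=\lceil\log_2R\rceil$. The projections $\Pi_r$ are now functions of $V$.

Take an independent copy of all these variables and condition on $(V,V')$. Then $W$ and $W'$ are independent and centred, and their laws are $\frac18$-stable.

For $r=J$, the conditional covariance of $\Pi_JW$ has Hilbert–Schmidt norm at most $w_JR\le1$. Theorem 4.4 and (5.4), applied conditionally, give $N_k(\Pi_JW)^2\le Lk$.

For $r<J$, put $S:=w_r^2\Pi_r$. Take a singular value decomposition $\Pi_r\Pi_r'=\sum_i\lambda_ix_iy_i^\top$ with $0<\lambda_i\le1$, and define the contractions
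$$A_1z:=\big(\sqrt{\lambda_i}\,\langle x_i,z\rangle\big)_i,\qquad A_2z:=\big(\sqrt{\lambda_i}\,\langle y_i,z\rangle\big)_i.$$
Then $\langle\Pi_rW,\Pi_r'W'\rangle=\langle A_1W,A_2W'\rangle$. We have $x_i\in\operatorname{ran}\Pi_r$ and $y_i\in\operatorname{ran}\Pi_r'$. So the conditional covariances of $A_1W$ and $A_2W'$ are both at most $w_r^2\operatorname{diag}(\lambda_i)$. The squared norm of this diagonal matrix is
$$w_r^4\operatorname{tr}(\Pi_r\Pi_r')=\langle S,S'\rangle.$$
By Theorem 4.4 and (5.4), the conditional $L^k$ norm of $\langle\Pi_rW,\Pi_r'W'\rangle$ is at most $C\sqrt{k\langle S,S'\rangle}+Lk$. Hence
$$N_k(\Pi_rW)^2\le C\sqrt k\,N_k(S)+Lk. \tag{5.6}$$

**Step 2: the matrix is spread.** We have $0\preceq S\preceq I$, and (4.1) gives $S\preceq4\,\mathbb E[XX^\top|V]$. In particular, $\operatorname{tr}S\le4R^2$ and $|S|\le2R$. For a projection $P$ of rank $d$, Jensen's inequality gives
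$$\|\langle S,P\rangle\|_p\le\min\Big\{d,\ \tfrac4{100}\operatorname{pen}(d,p)\Big\}\le\sqrt{dp}.$$

Let $Q\succeq0$ with $|Q|=1$. Its spectral projection $P_i$ for $(2^{-i-1},2^{-i}]$ has rank at most $4^{i+1}$, and
$$Q\preceq\sum_{0\le i\le2\log_2R}2^{-i}P_i+R^{-2}I.$$
Therefore $\|\langle S,Q\rangle\|_p\le L\sqrt p$. Splitting into positive and negative parts extends this to every symmetric $Q$ with $|Q|=1$.

After rescaling, Lemma 5.1 shows that $S/L$ is spread, and we may assume that $|S/L|\le R$. By the definition of $\omega$, it follows that $N_k(S)^2\le L\omega k$. Insert this into (5.6) and use the triangle inequality over $r\le J$. We obtain
$$N_k(X-\mathbb E[X|V])^2\le Lk(\sqrt\omega+1). \tag{5.7}$$

**Step 3: iteration.** Define $X_0:=X$ and $X_{i+1}:=\mathbb E[X_i|V_i]$, where $V_i$ is given by Lemma 5.2 for $X_i$. By Jensen's inequality, every $X_i$ is spread and bounded by $R$. So (5.7) holds for every difference $X_i-X_{i+1}$.

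Since $\Xi(X_0)\le R^2$, we have $\Xi(X_m)\le2$ for $m=\lceil2\log_2R\rceil$. Hence $N_k(X_m)^2\le\||X_m|\|_k^2\le Ck$. The triangle inequality now gives $N_k(X)^2\le Lk(\sqrt\omega+1)$. This is (5.5). ∎

## 6 Nonnegative data

If the exact data are nonnegative, linear tests suffice, and an elementary argument gives a smaller loss.

**Theorem 6.1.** *Let $\mathcal Y=L^2(\Omega)$ for a $\sigma$-finite measure space $\Omega$, and let Assumption 1 hold. Suppose that every $g\in\Theta$ is nonnegative, with $\|g\|_{L^1}\le R\sigma$ and $\|g\|_{L^\infty}\le R\sigma$. Then*
$$\Gamma_1(\Theta)\ge\frac{c\,\delta\,\sigma}{\sqrt{\log R}}.$$

*Proof.* Let $\varepsilon:=c_1\delta/\sqrt{\log R}$ with a small absolute $c_1>0$, and put $R_1:=R/\varepsilon$. Suppose that $\Gamma_1(\Theta)<c_0\varepsilon\sigma$. Lemma 3.2 gives a random function $X$ in $\Theta/(\varepsilon\sigma)$ such that
$$\|\langle\Phi,X\rangle^2\|_p\le C(p+\log R_1)\qquad(|\Phi|=1,\ p\ge1).$$

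For $t\in\Omega^k$, let $w(t):=\mathbb E\prod_iX(t_i)$. Where $w(t)>0$, let $\nu_t$ be the law of $X$ reweighted by the density $\prod_iX(t_i)/w(t)$. The moments $M_k:=\mathbb E\langle X,X'\rangle^k$ satisfy
$$M_k=\int w(t)^2\,dt,\qquad M_{k+1}=\int w(t)^2|m_{\nu_t}|^2\,dt.$$

We have $\int w\le R_1^k$ and $|m_{\nu_t}|\le R_1$. So the region $w<R_1^{-k-2}$ contributes at most $1$ to $M_{k+1}$. Elsewhere, the density of $\nu_t$ is at most $R_1^{2k+2}$. There, Hölder's inequality with $p=(2k+2)\log R_1$ gives $|m_{\nu_t}|^2\le C(k+1)\log R_1$. Thus
$$M_{k+1}\le C(k+1)M_k\log R_1+1,\qquad M_0=1.$$
By induction, $M_k\le k!\,(C\log R_1)^k$. If $c_1$ is small, then $\mathbb Ee^{\varepsilon^2\langle X,X'\rangle}-1\le\delta^2$. As after (3.2), this contradicts Assumption 1. ∎

**Example 6.2.** Let $T$ be convolution with a bounded probability density, as in the simulations of [13]. Let $\mathcal A$ be any set of nonnegative functions of mass at most one. Theorem 6.1 applies with $R$ of order $1/\sigma$. So a fixed list of probe elements is minimax for (1.2) up to a factor of order $\sqrt{\log(1/\sigma)}$ in the noise level. With counting measure, the theorem also covers every class of sets in the combinatorial testing problem of [2], under the worst-case risk.

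## 7 Conclusion and outlook

For a simple null hypothesis in Gaussian white noise, the functional $\Gamma$ determines the detection boundary of every bounded alternative up to a polylogarithmic factor. The modulus $\bar\rho$ determines the minimax separation radius to the same accuracy. Both are attained by tests whose probes are fixed before the single sample is observed.

Three questions remain open. First, we have not determined the best exponent in Theorem 3.1; by Example 3.6, it is at least $1/4$. Second, the probe lists come from a minimax argument and may be exponentially long, so no efficient algorithm is claimed. Third, composite null hypotheses, including the feature hypothesis $\langle\varphi,u^\dagger\rangle=0$ of [13], are not covered. For them, the log-likelihood ratio of two mixtures need not be convex, and Lemma 4.1 does not apply.

## A Standard inequalities

The Gaussian width of a bounded subset $F$ of a Euclidean space is $\mathsf w(F):=\mathbb E\sup_{f\in F}\langle G,f\rangle$.

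**(T1) Gaussian matrix series.** For $n_1\times n_2$ matrices $M_a$ and $p\ge1$,
$$\Big\|\,\big\|\textstyle\sum_aG_aM_a\big\|_{\rm op}\Big\|_p\le C\sqrt{p+\log(n_1+n_2)}\ \max\Big\{\big\|\textstyle\sum_aM_aM_a^\top\big\|_{\rm op},\ \big\|\textstyle\sum_aM_a^\top M_a\big\|_{\rm op}\Big\}^{1/2}.$$
This is the integrated form of [22, Theorem 1.5].

**(T2) Talagrand's comparison theorem.** Suppose that $\|\langle S,f\rangle\|_p\le\sqrt p\,|f|$ for all $f$ and all $p\ge1$. If $F$ is bounded and contains $0$, then
$$\Big\|\sup_{f\in F}\langle S,f\rangle\Big\|_p\le C\Big(\mathsf w(F)+\sqrt p\,\sup_{f\in F}|f|\Big).$$
This combines Theorems 8.5.5 and 8.6.1 of [23]. The vector $S$ need not be centred.

**(T3) Contraction.** If $\phi:[0,\infty)\to\mathbb R$ is $K$-Lipschitz and $F$ is a bounded set of positive semidefinite matrices, then $\mathsf w(\phi(F))\le K\,\mathsf w(F)$. Indeed, expanding in eigenbases of $A$ and $B$ gives $|\phi(A)-\phi(B)|\le K|A-B|$. The Sudakov–Fernique inequality [23, Theorem 7.2.11] then applies.

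**(T4) Gibbs variational principle.** We have $\log\mathbb E_\nu e^f=\sup_\mu\{\mathbb E_\mu f-D(\mu\|\nu)\}$.
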